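\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matR}{\mathbb{R}}
\newcommand{\matC}{\mathbb{C}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Complexity of hyperbolic 3-manifolds,\\ short geodesics, and Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
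\noindent
We determine the Matveev complexity of every closed orientable hyperbolic 3-manifold up to a universal multiplicative constant. It is comparable to the volume plus the sum of the partial quotients of the complex lengths of the short geodesics.

We also prove that:
\begin{itemize}
\item The same formula holds for compact manifolds with geodesic boundary;
\item The complexity of the long Dehn fillings of any cusped hyperbolic manifold grows linearly with the continued fractions of the slopes, at a rate bounded below universally;
\item The signature defect of a flat $\matR^{3,1}$-bundle on a 4-manifold is bounded linearly by the number of tetrahedra in the boundary.
\end{itemize}
\end{abstract}

\section*{Introduction}
By a \emph{triangulation} we mean a gluing of tetrahedra along their faces, with multiple and self-adjacencies permitted. All manifolds are oriented. For a closed hyperbolic 3-manifold $M$, the Matveev \emph{complexity} $c(M)$ is the least number of tetrahedra in a triangulation~\cite{Mat}.

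Costantino, Frigerio, Martelli, and Petronio~\cite{CFMP} identified the triangulations having $n$ tetrahedra with a class of cusped hyperbolic manifolds whose volume is proportional to $n$. The Dehn fillings of these manifolds exhaust the closed 3-manifolds. Filling breaks the link between tetrahedra and volume, since the volume stays bounded while the complexity tends to infinity. This leaves the question of which geometric quantity the complexity does measure. We answer it here up to a universal factor.

\paragraph{Twisting numbers}
Let $z\in\matC$ with $\im z>0$ and $0\le\re z<1$. Set $\zeta_1=1/z$ and, as long as $\re\zeta_j\ge1$, set
$$a_j=\lfloor\re\zeta_j\rfloor,\qquad \zeta_{j+1}=\frac1{\zeta_j-a_j}.$$
The process stops after $m\ge 0$ steps, and we put $\tw(z)=a_1+\dots+a_m$. This is the number of edges of the Farey tessellation that pass above or through $z$, vertical edges excluded. A closed geodesic $\gamma$ with length $\ell$ and rotation angle $\varphi\in[0,2\pi)$ has \emph{modulus} $z_\gamma=(\varphi+i\ell)/2\pi$ and \emph{twisting number} $\tw(\gamma)=\tw(z_\gamma)$. Let $\tw(M)$ be the sum of the twisting numbers of the primitive closed geodesics of $M$ shorter than $1/10$.

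\begin{teo}\label{main:teo}
There is a constant $C$ such that every closed hyperbolic $3$-manifold $M$ satisfies
$$C^{-1}\big(\vol(M)+\tw(M)\big)\le c(M)\le C\vol(M)+\tw(M).$$
\end{teo}

The upper bound comes from triangulating the thick part and inserting layered solid tori. The content of the theorem is that no triangulation of any $M$ beats this one by more than a fixed factor. We do not estimate $C$, and we do not treat cusped or non-hyperbolic manifolds.

\paragraph{Earlier work}
Thurston's inequality $\vol(M)\le v_3\,c(M)$, with $v_3\approx1.015$, gives the volume term~\cite{Thu}. Upper bounds by continued fractions appear in~\cite{Mat,MP}, and two-sided bounds for some hyperbolic families in~\cite{MPV}. Exact values are known for certain lens spaces, see~\cite{JRT,HS}.

The closest results are those of Lackenby and Purcell. They determined the complexity of elliptic and Sol manifolds up to universal constants~\cite{LP2}, and that of hyperbolic surface bundles up to constants depending on the genus of the fibre~\cite{LP1}. Theorem~\ref{main:teo} needs no fibration, and its constant depends on nothing. The idea of bounding complexity by signature defects is due to Cha~\cite{Cha}.

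\paragraph{Dehn filling}
Given a homology basis on a torus and a slope $s=p/q$, let $|s|$ be the sum of the partial quotients of $|p/q|$.

\begin{cor}\label{fill:cor}
Let $N$ be a cusped hyperbolic $3$-manifold with a homology basis on each cusp. There is $C_N$ such that, for all sufficiently long slopes $s_1,\dots,s_k$, one on each cusp,
$$C^{-1}\sum|s_i|-C_N\le c\big(N(s_1,\dots,s_k)\big)\le\sum|s_i|+C_N,$$
where $C$ is the constant of Theorem~\ref{main:teo}.
\end{cor}

Lower bounds of this kind were obtained for special slopes from the homology of the filled manifold~\cite{Cha2,JRST}. The corollary also covers fillings that are homology spheres.

\paragraph{Geodesic boundary}
For a compact hyperbolic manifold with non-empty geodesic boundary, $c(M)$ is the least number of tetrahedra in an ideal triangulation.

\begin{cor}\label{bd:cor}
For such manifolds $c(M)$ and $\vol(M)+\tw(M)$ agree up to a universal multiplicative constant.
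\end{cor}

\paragraph{Signatures}
Let $G={\rm PSL}_2(\matC)={\rm SO}_0(3,1)$. A representation $\rho:\pi_1(W)\to G$ defines a flat bundle with fibre $\matR^{3,1}$ on a compact 4-manifold $W$. We denote by $\sign_\rho(W)$ the signature of the intersection form with these coefficients. The next result is an analogue of the bound of~\cite{Cha} for representations that are not unitary.

\begin{teo}\label{sign:teo}
There is a constant $C$ such that, if $\partial W$ has a triangulation with $n$ tetrahedra, then $|\sign_\rho(W)-2\sign(W)|\le Cn$ for all $\rho$.
\end{teo}

\paragraph{Plan of the proof}
A partial quotient $a$ accounts for $a$ layered tetrahedra. Inserting a suitable torus knot exterior there brings their number down to $O(\sqrt a)$, but changes a signature defect by an amount proportional to $a$. So Theorem~\ref{sign:teo} bounds an alternating sum of partial quotients, with weights depending on $\rho$ (Sections~\ref{tube:sec} to~\ref{knot:sec}).

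To prevent cancellation we need many representations. We get them in Section~\ref{cone:sec} by raising the cone angles along the short geodesics to multiples of $2\pi$. Some geodesics may be unable to reach the desired angle. In Section~\ref{lower:sec} we show that this forces their tubes to have a special shape, and we handle them with quotients of $\pi_1(M)$.

\section{Continued fractions and tubes}\label{tube:sec}
This section sets up the geometry of the thin part and proves the upper bound. From now on $M$ is closed and hyperbolic, $\Gamma=\pi_1(M)$, $V=\vol(M)$, and $n=c(M)$, so $V\le v_3n$. The letter $C$ and the symbol $O(\cdot)$ refer to universal constants, which may change from line to line.

\paragraph{Continued fractions}
Let $z$ have partial quotients $a_1,\dots,a_m$. Define
$$(p_0,q_0)=(1,0),\quad (p_1,q_1)=(0,1),\quad (p_{j+1},q_{j+1})=a_j(p_j,q_j)+(p_{j-1},q_{j-1}).$$
Then $q_{j+1}\ge a_jq_j$ and $q_{j+2}\ge2q_j$, whence
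\begin{equation}\label{geom:eq}
\sum_{i\le j}q_i\le4q_j,\qquad\sum_{i>j}\frac1{q_i}\le\frac4{q_{j+1}}.
\end{equation}
For $w$ in the upper half-plane put $e_j(w)=q_jw-p_j$ and $\zeta_j(w)=-e_{j-1}(w)/e_j(w)$. At $w=z$ these are the numbers $\zeta_j$ of the Introduction. We have
\begin{equation}\label{cf:eq}
\zeta_j=a_j+\frac1{\zeta_{j+1}},\qquad e_j=\frac{\pm1}{q_j\zeta_j+q_{j-1}},\qquad|\im\zeta_j|=\frac{\im w}{|e_j|^2}.
\end{equation}
The sets $\{\re\zeta_j\ge t\}$, for integers $1\le j\le m$ and $1\le t\le a_j$, are closed half-discs bounded by Farey edges. We call them the \emph{half-discs of $z$}. In lexicographic order they form a decreasing sequence, and they all contain $z$. Their diameters are $1/\big(q_j(tq_j+q_{j-1})\big)$, so the $r$-th one has diameter at most $1/r$. In particular $\tw(z)\le1/\im z$, and $m\le C\log(1/\im z)$ when $\im z\le1/2$.

The \emph{height} of $w$ is
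$$h(w)=\max\big\{\im w/|qw-p|^2:\ (p,q)\in\matZ^2\setminus\{0\}\big\}\ge\sqrt3/2.$$
The \emph{weighted length} of a path is $\int h(w)|dw|/\im w$. Both are ${\rm SL}_2(\matZ)$-invariant.

\begin{lemma}\label{drift:lem}
Suppose a path of weighted length $D$ joins $z$ to $w$. Then their hyperbolic distance is at most $2D$, we have $|\zeta_j(w)-a_j|\le D+h(z)+1$ for $j\le m$, and $w$ lies in all the half-discs of $z$ except at most the last $C(D+1)$.
\end{lemma}

\begin{proof}
The first claim holds because $h\ge1/2$. For the second, note that $|d\zeta_j|=|dw|/|e_j|^2\le h|dw|/\im w$ and $|\im\zeta_j(z)|\le h(z)$. For the third it suffices to bound the number of Farey edges met by a path of weighted length at most 1. We may assume that the path starts in the standard fundamental domain. Since $h\ge\im w$, it then stays in the region $|\re w|\le3/2$, $\im w\ge e^{-2}/2$, which meets finitely many edges.
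\end{proof}

\paragraph{Tubes}
Let $X$ be a hyperbolic cone-manifold with underlying space $M$, singular along a possibly empty link, with all cone angles larger than $2\pi$. Its universal cover is CAT$(-1)$, so each non-trivial conjugacy class of $\Gamma$ contains a unique closed geodesic. For a primitive closed geodesic $\sigma$ of length $\ell_\sigma$, let $\alpha_\sigma$ be the cone angle if $\sigma$ is a singular component, and $2\pi$ otherwise. Set
$$y_\sigma=\ell_\sigma/\alpha_\sigma,\qquad A_\sigma=\alpha_\sigma\ell_\sigma=\alpha_\sigma^2y_\sigma.$$
We fix a small universal $\delta>0$ and call $\sigma$ \emph{short} if $A_\sigma\le3\delta$. We call $X$ \emph{admissible} if its singular components have $A_\sigma\le\delta$ and their lifts to the universal cover are pairwise at distance at least 6.

By the local Margulis lemma (see~\cite{KW}) there is a universal $\varepsilon\in(0,1)$ with the following property. If a point of the universal cover is at distance at least 2 from the singular set, then the elements of $\Gamma$ moving it by at most $\varepsilon$ generate a virtually nilpotent, hence cyclic, group.

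\begin{lemma}\label{tube:lem}
If $\delta$ is small enough and $X$ is admissible, the short geodesics have pairwise disjoint embedded tubes of radii $R_\sigma\ge10$, bounded by flat tori of systole $\varepsilon$.
\end{lemma}

\begin{proof}
A non-singular short geodesic stays at distance more than 2 from the singular set. Otherwise it would lie in the open 3-neighbourhood of a singular component, which contains no other primitive closed geodesic.

In the model tube about a short $\sigma$, the torus at radius $R$ has area $A_\sigma\sinh R\cosh R$. Define $R_\sigma$ as the radius where its systole is $\varepsilon$. For small $\delta$ we have $R_\sigma\ge10$, so the systole is not a meridian. Hence every point of the model within $R_\sigma$ of the axis is moved by at most $\varepsilon$ by a non-trivial power of $\sigma$.

Let $\xi$ be a lift of $\sigma$, and let $\xi'\ne\xi$ be a nearest singular line, at distance $r>2$. The open $r$-neighbourhood of $\xi$ is isometric to the model. If $r\le R_\sigma+2$, the point of the common perpendicular at distance 2 from $\xi'$ violates the choice of $\varepsilon$. So $r>R_\sigma+2$. A point common to two lifted tubes would therefore be at distance at least 2 from the singular set, which again violates the choice of $\varepsilon$.
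\end{proof}

Take a positive meridian $\mu$ and a longitude $\lambda$ on the tube about $\sigma$, and let $\ell_\sigma+i\varphi$ be the complex length of $\lambda$. The \emph{modulus} of $\sigma$ is $(\varphi+i\ell_\sigma)/\alpha_\sigma$. It has imaginary part $y_\sigma$, and a change of longitude adds an integer to it. If the modulus is $w$, the boundary torus $T_\sigma$ is obtained from a rescaling of $\matC/(\matZ+w\matZ)$ by stretching one direction by $\coth R_\sigma<2$. Here $\mu$ corresponds to $1$ and $\lambda$ to $w$. Therefore
\begin{equation}\label{area:eq}
C^{-1}h(w)\le\area(T_\sigma)=A_\sigma\sinh R_\sigma\cosh R_\sigma\le Ch(w),
\end{equation}
with $C$ independent of $\delta$. The tube has volume $\frac12\area(T_\sigma)\tanh R_\sigma$, so \emph{the heights of the moduli of the short geodesics add up to at most $C\vol(X)$}.

\paragraph{The upper bound}
Let $\calL$ be the set of primitive closed geodesics of $M$ of length at most $\delta/2\pi$. Geodesics shorter than $1/10$ are simple and disjoint~\cite{Mey}, and there are $O(V)$ of them. Those not in $\calL$ have bounded twisting number, so
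$$|\calL|\le CV,\qquad \sum_{\gamma\in\calL}h(z_\gamma)\le CV,\qquad 0\le\tw(M)-\sum_{\gamma\in\calL}\tw(\gamma)\le CV.$$
When $\gamma\in\calL$ is understood, $m,a_j,p_j,q_j$ refer to $z_\gamma$, and $v_j=q_j\lambda-p_j\mu$. A triangulated torus is \emph{marked} by a homology basis if it has two triangles and the basis is represented by edges.

\begin{lemma}\label{thick:lem}
The exterior of $\calL$ has a triangulation with $O(V)$ tetrahedra in which each boundary torus is marked by $(v_m,v_{m+1})$.
\end{lemma}

\begin{proof}
The complement of the tubes of radii $R_\gamma-1$ has uniformly bounded geometry. Attach a collar to each boundary torus. Along it, first deform the flat metric to a rescaling of $\matC/(\matZ+z_\gamma\matZ)$. Then contract the direction orthogonal to a shortest curve at unit exponential rate, until the height is at most 1. The collar has bounded geometry and volume $O(h(z_\gamma))$.

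Since $0\le\re\zeta_{m+1}<1$ and $\re(1/\zeta_{m+1})<1$, the modulus in the basis $(v_m,v_{m+1})$ lies, up to conjugation, in the Farey triangle $(0,1,\infty)$. The contraction keeps it there. So the new boundary tori, with these bases, vary in a compact set. A manifold of bounded geometry has a triangulation by uniformly bilipschitz simplices, whose number is linear in the volume. Only finitely many triangulations of the based boundary tori can occur, and each is converted to the marked one with $O(1)$ tetrahedra.
\end{proof}

Write the tube about $\gamma$ as the union of a solid torus marked by $(v_0,v_1)$ and of collars $U_1,\dots,U_m$, where the two ends of $U_j$ are marked by $(v_{j-1},v_j)$ and $(v_j,v_{j+1})$. As $v_{j+1}=a_jv_j+v_{j-1}$, we can triangulate $U_j$ by layering $a_j$ tetrahedra. This proves the upper bound in Theorem~\ref{main:teo}.

\section{Signatures of flat Lorentzian bundles}\label{sign:sec}
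Here we prove Theorem~\ref{sign:teo}. We write the signature defect as a sum of local terms, plus an error controlled by the boundary. The method is that of algebraic surgery~\cite{Ran}, and we recall what is needed.

\paragraph{Poincar\'e systems}
Let $K$ be a finite polyhedral complex with oriented cells. Suppose each cell $\tau$ carries a finite-dimensional real cochain complex $A(\tau)$, with compatible restriction maps to its faces, and a graded symmetric form $\beta_\tau$ pairing degree $p$ with degree $\dim\tau-p$. For a subcomplex $L$ let $A(L)$ be the complex of compatible families on $L$, and let $A(L,L')$ be the kernel of the restriction to $L'$. We speak of a \emph{Poincar\'e system} if for every cell:
\begin{itemize}
\item $A(\tau)\to A(\partial\tau)$ is onto;
\item $\beta_\tau(da,b)+(-1)^{|a|}\beta_\tau(a,db)=\sum_{\tau'}[\tau:\tau']\,\beta_{\tau'}(a,b)$, summing over the facets;
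\item $\beta_\tau$ pairs the cohomologies of $A(\tau,\partial\tau)$ and $A(\tau)$ perfectly.
\end{itemize}

\begin{lemma}\label{glue:lem}
If $K$ is a compact oriented PL manifold, the signed sum of the forms of the top cells pairs the cohomologies of $A(K,\partial K)$ and $A(K)$ perfectly.
\end{lemma}

\begin{proof}
Make $\check A=\bigoplus_\tau A(\tau)$ into a total complex using $d$ and the cellular boundary. Restriction to the top cells is a chain map $A(K,\partial K)\to\check A$. Filter both sides by vanishing on skeleta. The graded pieces of $\check A$ are sums of complexes $A(\sigma,\partial\sigma)$, each tensored with the chain complex spanned by the cells containing $\sigma$. The latter computes the local homology at $\sigma$, which is $\matR$ in top degree if $\sigma$ is interior and zero otherwise. So our map is a quasi-isomorphism.

The forms $\beta_\tau$ define a chain map from $\check A$ to the dual of $A(K)$. Filtering now by $\dim\tau$, the third axiom shows that it is also a quasi-isomorphism.
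\end{proof}

As usual, it follows that the signature of $A(\partial K)$ vanishes when $\dim K=5$.

\begin{lemma}\label{ext:lem}
A Poincar\'e system on the boundary of a $(d+1)$-cell extends over the cell, provided $4\nmid d$ or its signature is zero. The dimension is at most tripled.
\end{lemma}

\begin{proof}
Let $P$ be the complex of the boundary sphere. By Lemma~\ref{glue:lem} and the hypothesis, $H^*(P)$ contains a graded subspace equal to its own orthogonal. Lift it to a space $L$ of cocycles. Let $A$ be the direct sum of $L$ and of the contractible complex $P\oplus P[-1]$, which maps onto $P$.

The form of $P$ pulls back to a cocycle in the complex of graded symmetric forms on $A$. This cocycle vanishes on the deformation retract $L$, so it has a primitive $\beta$. That gives the second axiom. The pairing in the third axiom is then the one between $H^*(P)/L$ and $L$, which is perfect.
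\end{proof}

\paragraph{The local formula}
Subdivide the triangulation of $\partial W$ to a simplicial one with $O(n)$ simplices, extend it to $W$, and order the vertices. Represent $\rho$ by a simplicial 1-cocycle with values in $G$. Let $E$ be the orthogonal sum of the flat $\matR^{3,1}$-bundle and a trivial negative definite plane bundle. Its fibre has signature zero, and
$$\sign(W;E)=\sign_\rho(W)-2\sign(W).$$
Whitney forms with coefficients in $E$, paired by integration, form a Poincar\'e system on $W\times\{0\}$. It computes the twisted cohomology and its intersection form.

We extend this system to $W\times[0,1]$. For simplices $\tau$ of dimension $d=0,1,2,3$ in turn, put the zero complex on $\tau\times\{1\}$ and apply Lemma~\ref{ext:lem} to $\tau\times[0,1]$. For a 4-simplex $\tau$, put on $\tau\times\{1\}$ a definite or zero form in degree 2 that makes the signature of $\partial(\tau\times[0,1])$ vanish. Let $u(\tau)$ be the signature of this form, and apply the lemma again.

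We make these choices once for each ordered $d$-simplex with given holonomies $(g_{01},\dots,g_{d-1,d})\in G^d$. They involve linear algebra in bounded dimension, so they can be made semialgebraically. Thus $u$ is a bounded Borel function on $G^4$, independent of $W$.

The complex of $\partial(W\times[0,1])$ has signature zero. It is the orthogonal sum of the forms on the 4-simplices of $W\times\{1\}$ and of the complex $A'$ of $W\times\{0\}\cup\partial W\times[0,1]$. The map $H^2(W,\partial W;E)\to H^2(A')$ preserves the forms, and its cokernel has dimension at most $\dim A(\partial W\times[0,1])=O(n)$. Therefore
\begin{equation}\label{local:eq}
\sign(W;E)=\langle u,[W]\rangle+O(n),
\end{equation}
where $[W]$ is the fundamental chain. There is no error if $W$ is closed. Taking for $W$ the boundary of a 5-simplex, we see that $u$ is a cocycle on $G$.

Convolution in each homogeneous variable changes a bounded Borel cocycle into a continuous one, by the coboundary of a bounded cochain. The continuous bounded cohomology $H^4_{cb}(G;\matR)$ vanishes by~\cite{BS}, and the Appendix contains a proof. So $u$ is the coboundary of a bounded function $f$ on $G^3$. Hence $\langle u,[W]\rangle=\langle f,[\partial W]\rangle=O(n)$, and Theorem~\ref{sign:teo} follows from~\eqref{local:eq}.\qed

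\section{Torus knots in the tubes}\label{knot:sec}
We now turn signature bounds into inequalities between partial quotients. Let $B(t)=\{t\}(1-\{t\})$, where $\{t\}$ is the fractional part. This function is even and 1-Lipschitz. For $\gamma\in\calL$ put
$$F_\gamma(\theta)=\sum_{j=1}^m(-1)^ja_jB(q_j\theta),\qquad\text{and let}\qquad \calR=\sum_{\gamma\in\calL}\sum_{j=1}^m\sqrt{a_j}.$$

\begin{prop}\label{ineq:prop}
Let $\calG\subset\calL$ and $N_\calG=n+\calR+\sum_{\gamma\in\calL\setminus\calG}\tw(\gamma)$.
\begin{enumerate}
\item If $\rho:\Gamma\to G$ sends each $\gamma\in\calG$ to a loxodromic element with rotation angle $2\pi\theta_\gamma$, then
$\big|\sum_{\gamma\in\calG}F_\gamma(\theta_\gamma)\big|\le CN_\calG$.
\item If $d_{\gamma,j}\le\infty$ is the order of $\gamma^{q_j}$ in some fixed quotient of $\Gamma$, then
$$\Big|\sum_{\gamma\in\calG}\sum_{j=1}^m(-1)^j\frac{a_j}{d_{\gamma,j}^2}\Big|\le CN_\calG.$$
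\end{enumerate}
\end{prop}

\begin{proof}
We first build a manifold $M'$ with few tetrahedra. For $\gamma\in\calG$, fibre the collar $U_j$ by curves parallel to $v_j$, and remove a fibred solid torus. What is left is a pair of pants times a circle. Choose the section that meets the ends of $U_j$ in $v_{j-1}$ and $v_{j+1}$, and let $v'$ be its third boundary curve. This piece has a triangulation with $O(1)$ tetrahedra, with its third torus marked by $(v_j,v')$. The meridian of the removed solid torus is $v'\pm a_jv_j$, and the handedness of this twist alternates with $j$.

Put $r=\lfloor\sqrt{a_j}\rfloor$ and glue in the exterior of a torus knot $K$ of type $(r,r+1)$. We match the meridian of $K$ with $v_j$, and its longitude with the meridian just described. The exterior is Seifert fibred over a disc, with invariants $(r,\pm1)$ and $(r+1,\mp1)$ relative to a section bounded by the meridian. So it has a triangulation with $O(r)$ tetrahedra marked by the meridian and the regular fibre. That fibre differs from the longitude by $r(r+1)$ meridians. For the appropriate handedness of $K$ it is therefore glued to $v'\pm(a_j-r(r+1))v_j$, and $O(r)$ further tetrahedra match the markings. The handedness depends only on the parity of $j$.

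Do this for all $j$ and all $\gamma\in\calG$, and keep the layered triangulations of the other tubes. By Lemma~\ref{thick:lem} the resulting manifold $M'$ has $O(N_\calG)$ tetrahedra.

We join $M$ to $M'$ by the usual cobordism for satellite operations~\cite{COT}. The 0-surgery on $K$ bounds a 4-manifold $Z_K$ over which its abelianization map to $\matZ$ extends. Glue each $Z_K$ to $M\times[0,1]$, identifying the surgery solid torus with the one removed from $U_j\times\{1\}$. This gives a cobordism $W$ from $M$ to $M'$. It has a retraction $\pi_1(W)\to\Gamma$, which on $Z_K$ factors through $\matZ$ and sends the generator to $\gamma^{q_j}$.

The signature of $Z_K$ twisted by $e^{2\pi it}$, minus its ordinary signature, is the Levine--Tristram signature of $K$ up to a bounded error (see~\cite{Con}). By the lattice point formula for torus knots~\cite{Lit} it equals
\begin{equation}\label{knot:eq}
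\pm2(-1)^ja_jB(t)+O(\sqrt{a_j}),
\end{equation}
uniformly in $t$, with a sign independent of $\gamma$ and $j$. By Mayer--Vietoris, each signature of $W$ used below is the sum of those of the pieces $Z_K$, up to $O(1)$ for each piece.

In case 1, the action of $\rho(\gamma^{q_j})$ splits $\matR^{3,1}$ into two invariant isotropic lines and a Euclidean plane rotated by $2\pi q_j\theta_\gamma$. The two lines contribute zero to the signature. So $\sign_\rho(Z_K)-2\sign(Z_K)$ is twice~\eqref{knot:eq} at $t=q_j\theta_\gamma$. We conclude by applying Theorem~\ref{sign:teo} to $W$.

In case 2, consider the $L^2$-signature of $W$ for the given quotient, minus its ordinary signature. This is the difference of the Cheeger--Gromov invariants of the two ends. Cha's theorem~\cite{Cha} bounds the Cheeger--Gromov invariant of a closed 3-manifold, for any homomorphism to any group, by a universal multiple of the number of tetrahedra. So the difference is $O(N_\calG)$.

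By induction from cyclic subgroups~\cite{COT}, the contribution of $Z_K$ is the average of~\eqref{knot:eq} over the characters of a cyclic group of order $d=d_{\gamma,j}$. The corresponding average of $B$ is $\frac16(1-d^{-2})$. Subtracting the inequality for $\Gamma$ itself, where all orders are infinite, gives the assertion.
\end{proof}

\section{Cone angles larger than $2\pi$}\label{cone:sec}
If all cone angles of $X$ are multiples of $2\pi$, its holonomy factors through $\Gamma$. In this section we construct many such $X$. We need estimates that do not deteriorate with the number of singular components.

\paragraph{Infinitesimal deformations}
We use the following result of Hodgson and Kerckhoff~\cite{HK1,HK2}. It places no restriction on the cone angles.

\begin{teo}\label{HK:teo}
Let a geodesic link in a closed hyperbolic cone-manifold contain the singular set, and have disjoint embedded tubes of radii $R_\sigma\ge1$. Then no non-trivial infinitesimal deformation of its complement fixes the holonomies of all the meridians, and the nearby cone structures are smoothly parametrized by the angles along the link. Moreover the moduli $w_\sigma$ satisfy
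$$\sum_\sigma\area(T_\sigma)\frac{|\dot w_\sigma|^2}{y_\sigma^2}\le C\sum_\sigma\area(T_\sigma)\,e^{-4R_\sigma}\Big(\frac{\dot\alpha_\sigma}{\alpha_\sigma}\Big)^2.$$
\end{teo}

Let us indicate how the inequality is read off. Near $\sigma$, the standard form of the deformation is $s\omega_m+t\omega_l$ in the notation of~\cite[\S2]{HK1}, with $2|s|=|\dot\alpha_\sigma|/\alpha_\sigma$ and $2|t|=|\dot w_\sigma|/y_\sigma$. The boundary terms computed there give for this form
$$\area(T_\sigma)\Big(-\tanh R_\sigma\,(2+\cosh^{-2}R_\sigma)|t|^2+O(e^{-2R_\sigma}|st|)+O(e^{-4R_\sigma}s^2)\Big).$$
The sum of these quantities over $\sigma$ is non-negative. For arbitrary cone angles this follows from the Hodge theory with tubular boundary of~\cite{HK2}, where the remaining boundary terms are non-positive once the radii are at least ${\rm arctanh}(1/\sqrt3)$.

Apply the theorem to the link of all short geodesics of an admissible $X$, and write $x_\sigma=\log(\alpha_\sigma/2\pi)$. By~\eqref{area:eq} we get
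\begin{equation}\label{HK:eq}
\sum_\sigma h(w_\sigma)\frac{|\dot w_\sigma|^2}{y_\sigma^2}\le C\sum_\sigma A_\sigma^2\,\dot x_\sigma^2,
\end{equation}
with $C$ independent of $\delta$.

\paragraph{A cube of structures}
We regard the elements of $\calL$ as conjugacy classes, so that $\alpha_\gamma$ and $y_\gamma$ make sense in any $X$ marked by a homotopy equivalence with $M$. Norms of vectors are Euclidean.

\begin{prop}\label{cube:prop}
For small $\delta$ there is a locally Lipschitz family of admissible cone-manifolds $X(s)$, for $s\in[0,\delta]^\calL$, with $X(0)=M$, whose singular components belong to $\calL$, and such that
\begin{equation}\label{law:eq}
\alpha_\gamma^2=\max\{4\pi^2,\ s_\gamma/y_\gamma\}\qquad(\gamma\in\calL).
\end{equation}
We have $\vol(X(s))\le CV$. Along any Lipschitz path, almost everywhere,
\begin{equation}\label{speed:eq}
\sum_{\sigma\ {\rm short}}h(w_\sigma)\frac{|\dot w_\sigma|^2}{y_\sigma^2}\le C\|\dot s\|^2.
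\end{equation}
\end{prop}

\begin{proof}
Let $\calX$ be the space of pairs $(X,s)$, where $X$ is marked and admissible, has its singular components in $\calL$, and satisfies~\eqref{law:eq}. We topologize it with the coordinates $x=(x_\sigma)$ of Theorem~\ref{HK:teo}, for $\sigma$ short.

Near a given pair, \eqref{law:eq} holds automatically for the classes that are not short, as they have $4\pi^2y_\gamma>\delta$. The remaining conditions are $x_\sigma=0$ for $\sigma\notin\calL$, and
$$x_\gamma=\tfrac12\log\max\big\{1,\ s_\gamma/(4\pi^2y_\gamma(x))\big\}\qquad\text{for }\gamma\in\calL.$$
By~\eqref{HK:eq} the map $x\mapsto(\log y_\sigma)$ is locally $C\delta$-Lipschitz. For small $\delta$ the contraction principle gives a unique nearby solution, Lipschitz in $s$. It is admissible, because Lemma~\ref{tube:lem} improves the distance between singular lines from 6 to 20. So $\calX\to[0,\delta]^\calL$ is a local homeomorphism.

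Along a lifted path, almost everywhere, each $\sigma$ has either $\dot x_\sigma=0$ or $x_\sigma>0$. In the second case $A_\sigma=s_\sigma$, so $2A_\sigma\dot x_\sigma=\dot s_\sigma-A_\sigma\dot y_\sigma/y_\sigma$. Substitute this in~\eqref{HK:eq} and absorb the last term, using $A_\sigma\le\delta$. We obtain~\eqref{speed:eq} and $\|(A_\sigma\dot x_\sigma)\|\le C\|\dot s\|$. By the Schl\"afli formula
\begin{equation}\label{schl:eq}
d\vol=-\tfrac12\sum A_\sigma\,dx_\sigma,
\end{equation}
the volume changes by at most $C|\calL|\le CV$ along a lifted segment.

Next we show that a lift of a segment defined on $[0,t_0)$ extends to $t_0$. By~\eqref{speed:eq}, the function $\log y_\sigma$ has bounded speed whenever $\sigma$ is short, whether or not $\sigma\in\calL$. So along this lift the lengths of all closed geodesics are bounded below, and the cone angles are bounded above. The volumes are bounded and the singular components have embedded tubes of radius 10. Hence the structures converge along a sequence $t\to t_0$, smoothly outside the tubes and as model tubes inside. Since ${\rm Out}(\Gamma)$ is finite, we may assume that the markings converge too. The limit lies in $\calX$, and the local homeomorphism at the limit extends the lift.

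Lifting the segments from $0$, starting at $M$, now gives the required family.
\end{proof}

\paragraph{Integral angles}
We would like to prescribe $\alpha_\gamma=2\pi k_\gamma$ for all $\gamma$ at once. But~\eqref{speed:eq} controls the moduli only on average, and a few of them may move so far that $A_\gamma$ would exceed $\delta$. We use the volume to decide which angles to give up. Put $c_0=\delta/64\pi^2$.

\begin{prop}\label{select:prop}
Given integers $k_\gamma\ge1$ for $\gamma\in\calL$, there is $X=X(s)$ with the following properties.
\begin{enumerate}
\item For each $\gamma$, either $\alpha_\gamma=2\pi k_\gamma$, or $\alpha_\gamma=2\pi\ne2\pi k_\gamma$ and $k_\gamma^2y_\gamma\ge c_0$. In the second case we call $\gamma$ \emph{released}.
\item Each $z_\gamma$ is joined to a point $w_\gamma$ by a path of weighted length $D_\gamma$, where $\sum D_\gamma\le CV$. If $\im w_\gamma<c_0$, then $\gamma$ is short in $X$ and has modulus $w_\gamma$.
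\end{enumerate}
\end{prop}

\begin{proof}
Property 2 holds for every $s$. Follow the modulus of $\gamma$ along the segment from $0$ to $s$, stopping early if $A_\gamma$ reaches $3\delta$. In that event $\alpha_\gamma=2\pi$, so $\im w_\gamma\ge c_0$. By Cauchy--Schwarz and~\eqref{speed:eq}, the sum of the weighted speeds is at most
$$C\Big(\sum_{\sigma\ {\rm short}} h(w_\sigma)\Big)^{1/2}\|s\|\le C\sqrt V\sqrt{|\calL|}\le CV.$$

For property 1, put $u_\gamma(s)=\min\{\delta,4\pi^2y_\gamma\}$. If $u_\gamma<\delta$ then $\gamma$ is short, so by~\eqref{speed:eq} the map $s\mapsto(\log u_\gamma)$ is $C$-Lipschitz, with $C$ independent of $\delta$. For $\kappa\in[1,\infty)^\calL$ consider the equations
$$s_\gamma=\min\{\delta,\ \kappa_\gamma^2u_\gamma(s)\}.$$
Their right-hand side is $C\delta$-Lipschitz in $s$. So for small $\delta$ they have a unique solution $s(\kappa)$, locally Lipschitz in $\kappa$. Changing a single coordinate of $\kappa$ by any amount changes $s$ by at most $2\delta$ in norm. It thus changes each $u_\gamma$ by a factor of at most 2. This is our last requirement on $\delta$.

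In $X(s(\kappa))$, if $s_\gamma<\delta$ then $\alpha_\gamma=2\pi\kappa_\gamma$ and $A_\gamma=s_\gamma$. If $s_\gamma=\delta$ then $A_\gamma=\delta$ or $\alpha_\gamma=2\pi$. Considering these three cases in~\eqref{schl:eq}, we see that the function
$$\mathcal E(\kappa)=-2\vol\big(X(s(\kappa))\big)+\delta\sum_\gamma(\log\kappa_\gamma-x_\gamma)$$
satisfies $d\mathcal E=\sum s_\gamma\,d\kappa_\gamma/\kappa_\gamma$ almost everywhere along any segment. Raising one $\kappa_\gamma$ from 1 to $k_\gamma$ therefore increases $\mathcal E$ by
$$I_\gamma=\int_1^{k_\gamma}\min\{\delta,t^2u_\gamma\}\,\frac{dt}t.$$
Choose $\kappa\in\prod\{1,k_\gamma\}$ minimizing
$$\mathcal E(\kappa)+\frac\delta{16}\,\#\{\gamma:\kappa_\gamma\ne k_\gamma\},$$
and take $X=X(s(\kappa))$.

Suppose $\kappa_\gamma=k_\gamma\ge2$ and $s_\gamma=\delta$. Then $t^2u_\gamma\ge\delta/8$ for $t\in[k_\gamma/2,k_\gamma]$, so $I_\gamma\ge\frac\delta8\log2>\frac\delta{16}$, contradicting minimality. Hence $s_\gamma<\delta$ and $\alpha_\gamma=2\pi k_\gamma$.

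If $\kappa_\gamma=1$ then $\alpha_\gamma=2\pi$ by~\eqref{law:eq}. If moreover $k_\gamma>1$, minimality gives $\delta/16\le I_\gamma\le k_\gamma^2u_\gamma\le4\pi^2k_\gamma^2y_\gamma$, with $u_\gamma$ and $y_\gamma$ evaluated in $X$.
\end{proof}

\paragraph{Counting representations}
A first application bounds the number of partial quotients. It is related to White's bound on the diameter in terms of presentation length~\cite{Whi}.

\begin{prop}\label{count:prop}
We have $\sum_{\gamma\in\calL}\log(1/\im z_\gamma)\le Cn$. Hence $\sum_{\gamma\in\calL}m\le Cn$.
\end{prop}

\begin{proof}
Write $Y_\gamma=1/\im z_\gamma$. For each integer vector $k$ with $1\le k_\gamma\le Y_\gamma^{1/4}$, take $X$ from Proposition~\ref{select:prop}, with holonomy $\rho_k:\Gamma\to G$. The group $H^1(\Gamma;{\rm Ad}\,\rho_k)$ injects into the cohomology of the complement of the short geodesics, as deformations fixing the meridians. So it vanishes by Theorem~\ref{HK:teo}. The conjugacy class of $\rho_k$ is thus open and dense in an irreducible component of ${\rm Hom}(\Gamma,G)$. This variety is defined by equations of bounded degree in $O(n)$ variables. By B\'ezout's inequality the $\rho_k$ fall into at most $e^{Cn}$ conjugacy classes.

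Call $\gamma$ \emph{stable} for $k$ if
$$D_\gamma+\log h(z_\gamma)+C_1\le\tfrac1{20}\log Y_\gamma,$$
where $C_1$ is a large constant. The sum of $\log Y_\gamma$ over the unstable $\gamma$ is at most $CV$. For stable $\gamma$, Lemma~\ref{drift:lem} gives $|w_\gamma-z_\gamma|\le Y_\gamma^{-9/10}$ and $k_\gamma^2\im w_\gamma<c_0$. So $\gamma$ is short and not released, and $\rho_k(\gamma)$ has rotation angle $2\pi k_\gamma\re w_\gamma$.

Suppose that $\rho_k$ and $\rho_{k'}$ are conjugate and that $\gamma$ is stable for both. Put $q=k_\gamma-k'_\gamma$. Equality of the rotation angles gives an integer $p$ with $|qz_\gamma-p|\le3Y_\gamma^{1/4-9/10}$. If $q\ne0$ this implies $h(z_\gamma)\ge Y_\gamma^{3/10}/9$, contradicting stability. So $k_\gamma=k'_\gamma$.

Once the stable set is specified, each conjugacy class therefore comes from at most $e^{CV}$ vectors $k$. Hence
$$\prod_\gamma\lfloor Y_\gamma^{1/4}\rfloor\le2^{|\calL|}e^{CV}e^{Cn}.\qedhere$$
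\end{proof}

\section{The lower bound}\label{lower:sec}
We now choose the integers $k_\gamma$ and complete the proofs. For $\gamma\in\calL$ let $t_j=a_j+\dots+a_m$, with $t_{m+1}=0$. Fix a parity $e\in\{0,1\}$ and set
$$J_\gamma=\{j\le m:\ j\equiv e\ ({\rm mod}\ 2),\ t_j\ge\tw(\gamma)/2\}.$$
Our goal is the inequality
\begin{equation}\label{goal:eq}
\sum_{\gamma\in\calL}\sum_{j\in J_\gamma}a_j\le C(n+\calR).
\end{equation}

\paragraph{Choice of the angles}
Fix $\eta\in(0,1/4)$ with $c_0/49\eta^2\ge16\pi/\varepsilon$. We prescribe $k_\gamma$ through an expansion of Ostrowski type:
$$k_\gamma=1+\sum_jb_jq_j,\qquad b_j=\begin{cases}\lfloor\eta a_j\rfloor&\text{if }j\in J_\gamma,\\0&\text{otherwise.}\end{cases}$$
Take $X$, $w_\gamma$, and $D_\gamma$ from Proposition~\ref{select:prop}. Let $\Delta_\gamma=C_2(D_\gamma+h(z_\gamma)+1)$, where $C_2\ge1/c_0$ is large enough for the last two bounds of Lemma~\ref{drift:lem} to be at most $\Delta_\gamma$. Then $\sum\Delta_\gamma\le CV$. Put
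$$\calG=\{\gamma\in\calL:\ \tw(\gamma)\ge16\Delta_\gamma\}.$$
The other geodesics have total twisting number $O(V)$. So they are harmless in~\eqref{goal:eq}, and $N_\calG\le C(n+\calR)$. Note also that $\sum_\gamma(m+\Delta_\gamma)\le C(n+\calR)$.

Fix $\gamma\in\calG$ and drop it from the notation. The point $w$ lies in at least $15\Delta$ half-discs, so $\im w<c_0$. Thus $\gamma$ is short in $X$, with modulus $w$. Put $x=\re w$.

\begin{lemma}\label{tune:lem}
We have $|F_\gamma(x)|\le C(m+\Delta)$ and
$$(-1)^eF_\gamma(kx)\ge\frac\eta{22}\sum_{j\in J_\gamma}a_j-C(m+\Delta).$$
If $\gamma$ is released, there is $j\in J_\gamma$ with
$$|\im\zeta_j(w)|\ge16\pi/\varepsilon,\qquad t_{j+1}\le\Delta,\qquad a_j\ge\tw(\gamma)/4.$$
\end{lemma}

\begin{proof}
Call $j$ \emph{early} if $t_j\ge8\Delta$. The indices in $J_\gamma$ are early, and the indices that are not early contribute $O(\Delta)$ to $F_\gamma$.

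Let $j$ be early. If $t_{j+1}>\Delta$ then $\re\zeta_{j+1}(w)\ge1$. So by~\eqref{cf:eq} the number $\zeta_j(w)-a_j$ has positive real part and modulus at most 1. If instead $t_{j+1}\le\Delta$ then $a_j\ge7\Delta$, so $|\zeta_j(w)-a_j|\le a_j/7$. In both cases $u_j=\zeta_j(w)+q_{j-1}/q_j$ satisfies $\re u_j\ge6a_j/7$ and $|u_j|\le3a_j$. Since $e_j(w)=\pm1/(q_ju_j)$, the number $r_j=|q_jx-p_j|$ satisfies
$$\frac1{11a_jq_j}\le r_j\le\frac2{a_jq_j}.$$

Expand $kq_jx$ according to the definition of $k$. Modulo 1, the term $b_iq_iq_jx$ equals both $\pm b_iq_ir_j$ and $\pm b_iq_jr_i$. Use the first form for $i\le j$ and the second for $i>j$. By~\eqref{geom:eq},
$$\sum_{i<j}b_iq_ir_j\le\frac2{a_jq_j}\sum_{i<j}q_{i+1}\le\frac8{a_j},\qquad
\sum_{i>j}b_iq_jr_i\le2q_j\sum_{i>j}\frac1{q_i}\le\frac8{a_j}.$$
The remaining term $q_jx$ is within $2/a_j$ of an integer. So $a_jB(q_jx)=O(1)$, and
$$a_jB(kq_jx)=a_jB(b_jq_jr_j)+O(1).$$
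The main term vanishes for $j\notin J_\gamma$. For $j\in J_\gamma$ we have $b_jq_jr_j\le2\eta\le1/2$, so the main term is at least $b_j/22$. This proves the first two assertions.

If $\gamma$ is released then $k>1$. Let $j$ be the largest index with $b_j\ne0$. Then $\eta a_j\ge1$, and~\eqref{geom:eq} gives $k\le6\eta a_jq_j$. Therefore
$$|\im\zeta_j(w)|=q_j^2|u_j|^2\im w\ge\frac{36}{49}\,a_j^2q_j^2\,\frac{c_0}{k^2}\ge\frac{c_0}{49\eta^2}\ge\frac{16\pi}\varepsilon.$$
In particular $|\zeta_j(w)-a_j|>1$, which forces $t_{j+1}\le\Delta$. Then $a_j\ge\tw(\gamma)/2-\Delta\ge\tw(\gamma)/4$.
\end{proof}

The holonomy of $X$ gives $\gamma\in\calG$ the rotation angle $2\pi x$ if it is released, and $2\pi kx$ otherwise. So Lemma~\ref{tune:lem} and Proposition~\ref{ineq:prop}(1) show that the geodesics of $\calG$ that are not released contribute at most $C(n+\calR)$ to~\eqref{goal:eq}.

\paragraph{Released geodesics}
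For each released $\gamma\in\calG$ let $j$ be the index given by Lemma~\ref{tune:lem}, and put $L=\lceil8\pi/\varepsilon\rceil$. The next lemma is a version of the coning construction for cusps (see~\cite{FM}).

\begin{lemma}\label{cone:lem}
There is a quotient of $\Gamma$ in which each released $\gamma\in\calG$ has order $Lq_j$ and each other $\gamma\in\calG$ has infinite order.
\end{lemma}

\begin{proof}
Let $T$ be the torus bounding the tube of a released $\gamma$ in $X$. Let $\Lambda\subset\pi_1(T)$ be generated by $\mu$ and $Lv_j$, so that $\pi_1(T)/\Lambda$ is cyclic of order $Lq_j$, generated by $\lambda$.

In $\matZ+w\matZ$, a vector not parallel to $e_j(w)$ is at least $|\im\zeta_j(w)|$ times as long as $e_j(w)$. Since $v_j$ has length at least $\varepsilon$ on $T$, the classes not parallel to it have length at least $8\pi$. The elements of $\Lambda$ parallel to $v_j$ are multiples of $Lv_j$. So the cover $T_\Lambda$ of $T$ has systole at least $8\pi$.

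Near $T$ the metric is $dr^2+f(r)^2du^2+g(r)^2dv^2$, with $f=\sinh r/\sinh R$ and $g=\cosh r/\cosh R$. Redefine $f$ and $g$ on $[R-2,R)$ as smooth convex increasing functions, unchanged near $R$ and equal to $(r-R+2)/4$ near $R-2$. The new metric has non-positive curvature. Near $r=R-2$ it is the quotient by $\pi_1(T)/\Lambda$ of the Euclidean cone over $\frac14T_\Lambda$. This flat torus has systole at least $2\pi$, so it is CAT(1) and its cone is CAT(0).

Replace the tubes of all released geodesics of $\calG$ in this way. As the cone angles of $X$ exceed $2\pi$, we obtain a compact orbispace of non-positive curvature. Its fundamental group is the quotient of $\Gamma$ by the relations $\gamma^{Lq_j}=1$. Such an orbispace is developable with CAT(0) universal cover~\cite[III.$\mathcal G$.2.15]{BH}, so its local groups inject. The other elements of $\calG$ are still closed geodesics avoiding the cone points, and hence have infinite order.
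\end{proof}

Apply Proposition~\ref{ineq:prop}(2) to this quotient. Only released geodesics contribute. For each of them, the index $j$ gives $(-1)^ea_j/L^2$. An index $i<j$ has $d_{\gamma,i}\ge q_j/q_i\ge a_i$, so it gives at most 1 in absolute value. The indices $i>j$ give at most $t_{j+1}\le\Delta_\gamma$ together. Since $a_j\ge\tw(\gamma)/4$, the released geodesics of $\calG$ have total twisting number at most $C(n+\calR)$. This completes the proof of~\eqref{goal:eq}.

\paragraph{Conclusion}
We can now prove the statements of the Introduction that remain.

\begin{proof}[Proof of Theorem~\ref{main:teo}]
The partial quotients $a_j$ with $t_j\ge\tw(\gamma)/2$ add up to at least $\tw(\gamma)/2$. Put $S=\sum_{\gamma\in\calL}\tw(\gamma)$. Adding~\eqref{goal:eq} for the two parities gives $S\le C(n+\calR)$. By Cauchy--Schwarz and Proposition~\ref{count:prop},
$$\calR\le\Big(S\sum_{\gamma\in\calL} m\Big)^{1/2}\le C\sqrt{nS}.$$
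Hence $S\le Cn$. Since $\tw(M)\le S+CV$ and $V\le v_3n$, the lower bound follows. The upper bound was proved in Section~\ref{tube:sec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fill:cor}]
For the upper bound, attach layered solid tori to a fixed triangulation of the compact core of $N$. For the lower bound we use the hyperbolic Dehn filling theorem~\cite{Thu}. For long slopes the filling is hyperbolic and its cores are shorter than $1/10$. Their moduli, expressed in the fixed bases, are close to the cusp shapes of $N$. So the twisting number of the $i$-th core differs by a bounded amount from the number of Farey edges separating a fixed triangle from $s_i$. That number is $|s_i|+O(1)$, and Theorem~\ref{main:teo} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bd:cor}]
Let $DM$ be the double. Truncating and subdividing an ideal triangulation gives $c(DM)\le Cc(M)$. Cutting along an incompressible surface does not increase complexity~\cite{Mat}, so $c(M)\le c(DM)$.

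A geodesic of $DM$ shorter than $1/10$ that meets $\partial M$ meets its mirror image, so it coincides with it. Its rotation angle is then $0$ or $\pi$, and its twisting number is at most 1. Thus $\tw(DM)=2\tw(M)+O(\vol(M))$, and we apply Theorem~\ref{main:teo} to $DM$.
\end{proof}

\appendix
\section{Bounded cohomology in degree four}
The vanishing of $H^4_{cb}(G;\matR)$ used in Section~\ref{sign:sec} is due to Bucher and Savini~\cite{BS}. We include a direct proof.

This group is computed by the bounded measurable alternating invariant functions on powers of $S^2=\partial\matH^3$, with the homogeneous coboundary $\partial^*$ (see~\cite{Mon}). Let $u$ be such a 4-cocycle, and let $\nu_x$ be the visual measure from $x\in\matH^3$. Integrate the first $p$ variables of $u$ against $d\nu_x$, and the next one against $\nu_x$. This gives an equivariant $p$-form $\omega_p$ on $\matH^3$, depending on $4-p$ points of $S^2$, and uniformly bounded. Since $d\nu_x$ has total mass zero, after rescaling the $\omega_p$ the cocycle identity reads
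$$\partial^*\omega_0=u,\qquad d\omega_p=\partial^*\omega_{p+1}\quad(p=0,1,2).$$
By equivariance $\omega_3$ is a constant multiple of the volume form. So $\partial^*\omega_3=0$ and $\omega_2$ is closed.

Contracting $\matH^3$ radially onto the geodesic $\xi_0\xi_1$ gives an equivariant primitive $\beta$ of $\omega_2(\xi_0,\xi_1)$. It is bounded, because the contraction shrinks vectors exponentially. The bounded 1-form $\omega_1-\partial^*\beta$ is closed. Let $\phi(x;\xi_0,\xi_1,\xi_2)$ be its primitive vanishing at the centre of the ideal triangle $\xi_0\xi_1\xi_2$. Then $\phi$ is invariant, alternating, and uniformly Lipschitz in $x$. The function $f=\omega_0-\partial^*\phi$ does not depend on $x$, so it is an invariant primitive of $u$.

It remains to bound $f$. Up to permutations and $G$, four distinct points are $(\infty,1,0,t)$ with $|t|\le1$ and $|1-t|\ge1/2$. Fix $o\in\matH^3$. Then
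$$\partial^*\phi(o)=\phi(o;1,0,t)-\phi(o;\infty,0,t)+\phi(o;\infty,1,t)-\phi(o;\infty,1,0).$$
The last two terms are bounded, as their triangles have centres at bounded distance from $o$. The map $g(w)=(1-t)w/(1-w)$ varies in a compact subset of $G$ and sends $(1,0,t)$ to $(\infty,0,t)$. So the first two terms add up to $\phi(go;\infty,0,t)-\phi(o;\infty,0,t)$, which is bounded too. Since $\omega_0$ is bounded, so is $f$.\qed

\end{document}
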